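\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\def\cA{{\cal A}}
\def\cB{{\cal B}}
\def\cC{{\cal C}}
\def\cH{{\cal H}}
\def\cM{{\cal M}}
\def\cQ{{\cal Q}}
\def\C{{\mathbf C}}
\def\Z{{\mathbf Z}}
\def\T{{\mathbf T}}
\def\one{{\mathbf 1}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\def\id{{\rm id}}
\def\sVec{{\rm sVec}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[section]
\newenvironment{proof}{\noindent{\bf Proof. }}{\hfill$\square$\medskip}

\begin{document}

\title{The torus algebra and the semisimplicity of three-dimensional
topological field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

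\tableofcontents

\begin{abstract}
Three-dimensional topological quantum field theories that extend to circles
are known to come from modular categories. We show that Atiyah's axioms alone
allow more. We construct a one-parameter family of theories, defined on all
oriented bordisms and with values in ordinary complex vector spaces, which are
not semisimple and do not extend. We also prove that a failure of
semisimplicity is always visible on the 2-sphere: if the algebra of the sphere
is semisimple, then so is the algebra of the torus, and the 3-manifold
invariant is a sum of surgery invariants of ribbon fusion categories. No
positivity is assumed. The proof adapts Lov\'asz's argument with the
idempotents of graph algebras.
\end{abstract}

\section{Introduction}

A {\it topological quantum field theory} (TQFT) in dimension $2+1$, in the
sense of Atiyah \cite{At}, assigns a finite dimensional complex vector space
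$Z(\Sigma)$ to every closed oriented surface and a linear map $Z(M)$ to every
oriented bordism between surfaces. Gluing corresponds to composition, and
disjoint union to tensor product. In particular, every closed 3-manifold gets
a number.

The standard examples are the theories that Reshetikhin and Turaev
\cite{RT,Tu} built from modular categories (with trivial anomaly), and their
direct sums. These {\it extend to circles}: they can be defined on surfaces
with boundary and 3-manifolds with corners, with a linear category assigned to
the circle. Bartlett, Douglas, Schommer-Pries and Vicary \cite{BDSV} proved
that every theory that extends to circles is a direct sum of theories given by
modular categories; see also Lim \cite{Lim}.

This leaves a basic question: does every TQFT extend to circles? Juh\'asz
\cite{Ju} described all TQFTs by generators and relations, and found theories
that do not extend when the tensor product axiom is weakened to lax
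monoidality. The known non-semisimple theories also give up one of the axioms.
They use only connected surfaces \cite{KL}, or only admissible bordisms
\cite{BCGP,DGGPR}, or graded vector spaces with odd elements \cite{RW}. To our
knowledge, the question has remained open for TQFTs in the strict sense.

We show that the answer is negative. Our examples depend on a complex
parameter, their Dehn twists on the torus have infinite order, and their
invariants are given by a short formula in twisted homology.

We also find where such behavior comes from. The spaces of the sphere and of
the torus are commutative algebras, and in our examples the first one contains
a nilpotent element. We prove that if it contains none, then neither does the
second, and the invariants of the theory are given by the surgery formula of
Reshetikhin and Turaev, for a class of categories slightly wider than the
modular ones.

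The method for this second result comes from Lov\'asz's determination of the
rank of connection matrices \cite{Lo}. There, labeled graphs generate a
subalgebra of a finite dimensional commutative algebra. The subalgebra need
not separate the points of the spectrum, but it contains the idempotent of
each class of points that it cannot separate. Taking the trace of this
idempotent gives a sum in which nothing cancels. We use handles of a surface
in place of labeled graphs. In \cite{Lo} cancellation is excluded because the
weights are positive; here it is excluded because all terms in a class turn
out to be equal. We then recover the category by factoring out the kernels of
connection matrices. This device is due to Freedman, Lov\'asz and Schrijver
\cite{FLS} for graphs, and is the universal construction of \cite{BHMV} for
manifolds. McNamara and Wang \cite{MW} recently combined it with Tannaka
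duality to recover unitary field theories from their partition functions.

\section{Field theories and their algebras}\label{DEFS}

All manifolds are smooth, compact and oriented. A TQFT is a symmetric monoidal
functor from the category of closed surfaces and 3-dimensional bordisms to the
category of complex vector spaces. If the two ends of a bordism
$M:\Sigma\to\Sigma$ are glued together, the resulting closed manifold has
value $\tr Z(M)$.

Every TQFT comes with two commutative Frobenius algebras. The {\it sphere
algebra} is $\cA=Z(S^2)$, with the product given by $S^3$ with three balls
removed. The {\it torus algebra} is $\cB=Z(\T)$, where $\T=S^1\times S^1$; it
is the Frobenius algebra of the two-dimensional theory
$Y\mapsto Z(Y\times S^1)$. We recall a result of Sawin \cite{Sa}.

\begin{lemma}\label{SAWIN}
If $\cA$ is semisimple, then $Z$ is a finite direct sum of TQFTs with
one-dimensional sphere algebras. In particular, its spaces for connected
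surfaces (with their mapping class group actions) are the direct sums, and its
values on connected closed 3-manifolds are the sums, of those of the summands.
\end{lemma}

By \cite{BDSV}, a theory that extends to circles (with values in additive,
idempotent complete $\C$-linear categories) has a semisimple sphere algebra.
When we try to get a modular category out of a general TQFT, we meet two
obstacles.

\medskip

\noindent{\bf Nilpotents.} The first is that $\cA$ need not be semisimple. For
a group $G$, let $\#G$ be its order if it is finite, and $0$ otherwise. For
$\alpha\in H^1(M;\Z/2)$, let $\Z_\alpha$ be the local system of integers on
which a loop $\gamma$ acts by $(-1)^{\alpha(\gamma)}$.

\begin{theorem}\label{EXAMPLE}
For every $t\in\C$ there is a TQFT $Z_t$ with sphere algebra
$\C[\xi]/(\xi^2)$ such that for every connected closed 3-manifold $M$,
\begin{equation}\label{ZT}
Z_t(M)=\frac t2\,\bigl(\#H_1(M;\Z)\bigr)^2
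+2\sum_{0\ne\alpha\in H^1(M;\Z/2)}\bigl(\#H_1(M;\Z_\alpha)\bigr)^2 .
\end{equation}
The space of the surface of genus $g$ has dimension $2$ for $g=0$, $224$ for
$g=1$, and $2^{6g+1}$ for $g\ge2$. The Dehn twist along an essential curve on
the torus acts with infinite order.
\end{theorem}

Since $Z_t(S^3)=t/2$, this answers the question of the introduction.

\begin{corollary}
There are continuum many pairwise non-isomorphic TQFTs that do not extend to
circles.
\end{corollary}

\noindent{\bf Signs.} The second obstacle is milder: the spaces that we attach
to spheres with marked points are naturally super vector spaces. We use the
terminology of \cite{EGNO} for tensor categories. An object is {\it
transparent} if its double braiding with every object is the identity. Call a
ribbon fusion category {\it nearly modular} if it has exactly two transparent
simple objects, the unit $\one$ and an object $\pi$ of dimension $-1$ and
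twist $1$. For example, if $\cC_0$ is modular and $\sVec$ is the category of
finite dimensional super vector spaces, then $\cC_0\boxtimes\sVec$ is nearly
modular.

For a framed oriented link $L\subset S^3$, let $M_L$ be the result of surgery
on $L$. If $\phi$ colors the components of $L$ by simple objects of a ribbon
category, let $\langle L,\phi\rangle$ be the usual link invariant, normalized
to be $1$ on the empty link.

\begin{theorem}\label{MAIN}
Let $Z$ be a TQFT with $\dim Z(S^2)=1$. Then there are a nearly modular
category $\cC$ and a number $D$ with $D^2=\frac12\dim\cC$ such that for every
framed oriented link $L$ with components $K_1,\dots,K_m$,
\begin{equation}\label{SURGERY}
Z(M_L)=D^{-m-1}\sum_\phi\Bigl(\prod_{r=1}^m\frac{\dim\phi(K_r)}2\Bigr)
\langle L,\phi\rangle .
\end{equation}
\end{theorem}

If $\cC=\cC_0\boxtimes\sVec$, then (\ref{SURGERY}) is the Reshetikhin--Turaev
formula for $\cC_0$. We do not decide whether the factor $\sVec$ can always be
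split off. The consequences below do not depend on this. Each of them fails
for the family $Z_t$.

\begin{corollary}\label{RIGID}
The TQFTs with semisimple sphere algebra give only countably many invariants
of closed 3-manifolds, and all values of these are algebraic numbers. In each
such theory, every Dehn twist acts with finite order.
\end{corollary}

The main step toward Theorem \ref{MAIN} is worth stating separately.

\begin{lemma}\label{TORUS}
If $\dim Z(S^2)=1$, then the torus algebra is semisimple.
\end{lemma}

\section{The algebra of the torus}\label{ALG}

In this section and the next, we assume that $\dim Z(S^2)=1$. Put $z=Z(S^3)$.
This is the value of the Frobenius form of $\cA$ on the unit, so $z\ne0$. The
map of the cylinder $S^2\times[0,1]$ is $z^{-1}$ times the map of two disjoint
balls. Hence forming a connected sum divides the value of a disjoint union by
$z$.

Let $\mu$, $\Delta$ and $\eps$ be the product, coproduct and counit of $\cB$,
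and let $m_b$ be multiplication by $b\in\cB$. The bilinear form $\eps(ab)$ is
nondegenerate. Let $\sigma:\cB\to\cB$ be induced by the diffeomorphism
$(p,q)\mapsto(q^{-1},p)$ of $\T$, and put
\[
m'_b=\sigma m_b\sigma^{-1},\qquad u=\sigma(1).
\]

A solid torus, viewed as a bordism between $\emptyset$ and $\T$, is determined
by the curve on $\T$ that bounds a disk. For $1$ and $\eps$ this curve is the
first factor of $\T$. For $u$ and the functional $b\mapsto\eps(ub)$ it is the
second factor. Therefore
\begin{equation}\label{SOLID}
\eps(u^2)=Z(S^1\times S^2)=1,\qquad \eps(u\,\sigma(b))=\eps(b).
\end{equation}
Take the product of a pair of pants with $S^1$, and fill in one boundary torus
so that the factor $S^1$ bounds a disk. The result is the connected sum of two
solid tori, in both of which this factor bounds a disk. So
$ub=z^{-1}\eps(ub)u$. It follows that $e_0=zu$ is a nonzero idempotent and
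that $m_{e_0}$ is the rank one map $b\mapsto\eps(ub)u$. Since
$m'_bu=\sigma(b)$, we get from (\ref{SOLID}) that
\begin{equation}\label{VACUUM}
\tr(m_{e_0}m'_b)=\eps(b).
\end{equation}

The torus algebra acts on the space of every surface. Let $\gamma$ be an
oriented simple closed curve on $\Sigma$. Remove from $\Sigma\times[0,1]$ a
product neighborhood $D^2\times\gamma$ of $\gamma\times\{1/2\}$, identify the
new boundary $\partial D^2\times\gamma$ with $\T$, and insert $b\in\cB$ there.
This gives an operator $\rho_\gamma(b)$ on $Z(\Sigma)$. We have
$\rho_\gamma(1)=\id$. Enclosing two disks in a larger one shows that
$\rho_\gamma(a)\rho_\gamma(b)=\rho_\gamma(ab)$. Operators of disjoint curves
commute, since the curves can be moved past each other in $\Sigma\times[0,1]$.

Define the {\it handle elements}
\[
h_b=\mu(m'_b\otimes\id)\Delta(1)\qquad(b\in\cB).
\]
Since $\Delta(1)$ is the tensor dual to the form $\eps(ab)$, we have
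\begin{equation}\label{HANDLE}
\eps(ah_b)=\tr(m_am'_b).
\end{equation}
Write the surface $\Sigma_g$ of genus $g$ as the union of a sphere with $2g$
holes and $g$ annuli, and let $\gamma_1,\dots,\gamma_g$ be the cores of the
annuli, suitably oriented. Then
\begin{equation}\label{TRACE}
\eps(h_{b_1}\cdots h_{b_g})
=\tr\bigl(\rho_{\gamma_1}(b_1)\cdots\rho_{\gamma_g}(b_g)\bigr).
\end{equation}
Indeed, the right side is the value of $\Sigma_g\times S^1$ with $b_r$
inserted along $\gamma_r\times\{{\rm point}\}$. The part of this manifold over
the $r$-th annulus is the product of $\gamma_r$ with a pair of pants, namely
with $[0,1]\times S^1$ minus a disk. It is therefore multiplication by $b_r$,
with the two factors of the adjacent tori $\gamma_r\times S^1$ exchanged; that
is, it acts as $m'_{b_r}$. The rest of the manifold is the product of the
sphere with $2g$ holes and $S^1$. Assembling these pieces gives the left side.

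Finally, elements of $\cB$ can be used to color links. Let $L$ be a framed
oriented link in a closed 3-manifold $M$. View its exterior as a bordism from
copies of $\T$ to $\emptyset$, where the first factor of each $\T$ is the
framing longitude and the second is the meridian. If the components are
colored by $b_1,\dots,b_k\in\cB$, let $Z(M,L)$ be the value of the exterior on
$b_1\otimes\dots\otimes b_k$. Coloring a component by $1$ is the same as doing
surgery on it. The $0$-framed unknot in $S^3$ with color $b$ has value
$\eps(b)$.

\section{Proof of Theorem \ref{MAIN}}

\subsection{Proof of Lemma \ref{TORUS}}

Let $e_i$ $(i\in I)$ be the primitive idempotents of $\cB$, and let
$\chi_i:\cB\to\C$ be the character of the local algebra $\cB e_i$. Call $i$
{\it simple} if $\cB e_i=\C e_i$. The idempotent $e_0$ of Section \ref{ALG} is
one of the $e_i$, and $0$ is simple. If $i$ is simple, then $\eps(e_i)\ne0$ by
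nondegeneracy, and (\ref{HANDLE}) gives
\begin{equation}\label{SIMPLE}
\chi_i(h_b)\,\eps(e_i)=\eps(e_ih_b)=\tr(m_{e_i}m'_b).
\end{equation}

Let $\cH$ be the subalgebra of $\cB$ generated by $1$ and the handle elements.
Following \cite{Lo}, call two indices {\it equivalent} if their characters
agree on $\cH$. Let $\Psi$ be the class of $0$, and put
$w=\sum_{i\in\Psi}e_i$.

\begin{claim}\label{IDEM}
We have $w\in\cH$.
\end{claim}

A complex vector space is not a finite union of proper subspaces. So there is
an $a\in\cH$ with $\chi_i(a)\ne\chi_0(a)$ for all $i\notin\Psi$. Then $w$ is
the spectral idempotent of $a$ for the eigenvalue $\chi_0(a)$, and this is a
polynomial in $a$.

\begin{claim}\label{EQUAL}
For every $i\in\Psi$ and $b\in\cB$, we have $\eps(e_ih_b)=\eps(b)$.
\end{claim}

If $a$ is nilpotent, then $\eps(a'ah_1)=\tr m_{a'a}=0$ for all $a'$, and so
$ah_1=0$. If $i$ is not simple, then $\cB e_i$ contains a nonzero nilpotent
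element. Hence $e_ih_1$ is not invertible in $\cB e_i$, which means that
$\chi_i(h_1)=0$. If $i$ is simple, then $\chi_i(h_1)=1/\eps(e_i)$ by
(\ref{SIMPLE}). So every $i\in\Psi$ is simple and satisfies
$\eps(e_i)=\eps(e_0)$. Now (\ref{SIMPLE}) and (\ref{VACUUM}) give
\[
\eps(e_ih_b)=\chi_i(h_b)\eps(e_i)=\chi_0(h_b)\eps(e_0)=\eps(b).
\]

\begin{claim}\label{VANISH}
If $b$ is nilpotent, then $\eps(ah_b)=0$ for every $a\in\cH$.
\end{claim}

We may assume that $a=h_{b_1}\cdots h_{b_{g-1}}$ with $g\ge1$. By
(\ref{TRACE}), $\eps(ah_b)$ is the trace of a product of commuting operators.
One of them, $\rho_{\gamma_g}(b)$, is nilpotent, so the trace is $0$.

\medskip

For a nilpotent $b$, the three claims give
\[
0=\eps(wh_b)=|\Psi|\,\eps(b).
\]
So $\eps$ vanishes on the ideal of nilpotent elements. By nondegeneracy, this
ideal is $0$. This proves Lemma \ref{TORUS}.

\subsection{A lemma about marked surfaces}

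We now know that the $e_i$ form a basis of $\cB$. Choose square roots $s_i$ of
the numbers $\eps(e_i)$, and put $c_i=e_i/s_i$. Then
\begin{equation}\label{BASIS}
\begin{gathered}
\eps(c_i)=s_i,\qquad \eps(c_ic_j)=\delta_{ij},\qquad 1=\sum_is_ic_i,\\
c_i^2=s_i^{-1}c_i,\qquad \Delta(c_i)=s_i^{-1}c_i\otimes c_i .
\end{gathered}
\end{equation}
From now on, ``color $i$'' means the color $c_i$.

Consider two points of color $i$ on a colored link. Remove small balls around
them, and identify the two boundary spheres by the reflection that reverses
the direction of the link and preserves its framing. The loose ends join up to
form a framed oriented link in a new manifold. We call this a {\it splice}. On
the exterior of the link, a splice identifies two meridional annuli, which
amounts to gluing on the product of a pair of pants with the meridian. The
pair of pants acts by $\Delta$ if the two points were on different components,
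and by $\mu$ otherwise. In both cases, (\ref{BASIS}) shows that
\begin{equation}\label{SPLICE}
\text{a splice at two points of color $i$ divides $Z(M,L)$ by $s_i$.}
\end{equation}

A {\it marked surface} is a closed surface with finitely many points, each
carrying a tangent direction, a sign and a color in $I$. Its {\it degree} is
the vector in $\Z^I$ that counts the points of each color with their signs.
Let $\cM$ be the category of marked surfaces and bordisms containing framed
oriented $I$-colored tangles. It is symmetric monoidal and rigid. Its
morphisms preserve the degree.

\begin{lemma}\label{MARKED}
There is a symmetric monoidal functor $V:\cM\to\sVec$ with $V(M,L)=Z(M,L)$ for
closed $M$. Each space $V(X)$ is purely even or purely odd, and it is even if
$X$ has degree $0$.
\end{lemma}

To prove this, we first enlarge $\cM$. We allow a bordism to have an
additional unmarked incoming boundary $\Sigma'$, decorated with a vector of
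$Z(\Sigma')$. The value of a closed morphism is defined as before, with this
vector inserted. It is multiplicative under disjoint union, and (\ref{SPLICE})
still holds.

The {\it connection matrix} of two marked surfaces $X$ and $Y$ has a row for
each morphism $f:X\to Y$ and a column for each morphism $f':Y\to X$. The entry
is the value of the closed morphism obtained by gluing $f$ and $f'$ along both
$X$ and $Y$. Take formal linear combinations of morphisms, and factor out the
kernels of these matrices. The kernels form a tensor ideal, since composing or
tensoring a row with a fixed morphism and then gluing on a column is the same
as gluing on another column. Adjoin direct sums and images of idempotents. We
get a rigid symmetric monoidal $\C$-linear category $\cQ$ with unit
$\one=\emptyset$. In it $\End(\one)=\C$, every closed morphism equals its
value, and the pairings $\tr(f'f)$ are nondegenerate.

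\begin{claim}\label{DEGZERO}
A marked surface of degree $0$ is isomorphic in $\cQ$ to $\one^{\oplus n}$ for
some $n\ge0$.
\end{claim}

First let $\Sigma$ be unmarked. Dual bases of $Z(\Sigma)$ and $Z(-\Sigma)$
give morphisms $v_k:\one\to\Sigma$ and $v^k:\Sigma\to\one$ with
$v^kv_l=\delta_{kl}$. The gluing law of $Z$ says that
$\sum_kv_kv^k=\id_\Sigma$ in $\cQ$. So the claim holds for $\Sigma$.

Now let $X$ have degree $0$. Match every positive point with a negative point
of the same color. For each pair, attach a 1-handle to the top of
$X\times[0,1]$ at the two points, and join the vertical arcs below them
through the core of the handle. This gives a morphism $W:X\to\Sigma$ with
$\Sigma$ unmarked. Let $\overline W:\Sigma\to X$ be its mirror image, with the
arcs reversed. Each handle and its mirror image form a copy of
$S^2\times[0,1]$ containing two parallel arcs. Thus $\overline WW$ is obtained
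from the identity of $X$ by one splice for each pair. By (\ref{SPLICE}), it is
a nonzero multiple of $\id_X$ in $\cQ$. So $X$ is a direct summand of
$\Sigma$, and the claim follows.

\begin{claim}\label{INVERT}
Every marked surface is isomorphic in $\cQ$ to $Y^{\oplus k}$ for some
invertible object $Y$ and some $k\ge0$.
\end{claim}

Let $X$ be a marked surface that is nonzero in $\cQ$. By Claim \ref{DEGZERO},
$X\otimes X^*\cong\one^{\oplus n}$. By duality, both $\End(X)$ and $\End(X^*)$
have dimension $n$. The algebra homomorphism
\[
\End(X)\otimes\End(X^*)\longrightarrow\End(X\otimes X^*)\cong\C^{n\times n}
\]
preserves the nondegenerate trace forms, so it is injective. By counting
dimensions, it is bijective. Hence $\End(X)$ has no nontrivial ideals and is a
full matrix algebra. So $X\cong Y^{\oplus k}$ with $\End(Y)=\C$. The object
$Y\otimes Y^*$ is a summand of $\one^{\oplus n}$, and
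$\dim\Hom(\one,Y\otimes Y^*)=1$. Thus $Y\otimes Y^*\cong\one$, as claimed.

\medskip

Suppose that two of these invertible objects $Y,Y'$ come from surfaces of the
same degree. Then $Y^*\otimes Y'$ is an invertible summand of some
$\one^{\oplus n}$, so $Y\cong Y'$. If the degrees differ, then $\Hom(Y,Y')=0$.
So $\cQ$ is semisimple, and its simple objects are invertible and form a
subgroup of $\Z^I$. In particular, $\cQ$ is finitely generated as a tensor
category, and the $n$-th tensor power of an object of length $k$ has length
$k^n$.

Deligne \cite{De} proved that a finitely generated symmetric tensor category
over $\C$, in which the lengths of tensor powers of each object grow at most
exponentially, has a $\C$-linear symmetric monoidal functor to $\sVec$. Let
$V$ be the composite of $\cM\to\cQ$ with such a functor. Invertible objects go
to even or odd lines, so Lemma \ref{MARKED} follows from Claims \ref{DEGZERO}
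and \ref{INVERT}.

\subsection{From Lemma \ref{MARKED} to Theorem \ref{MAIN}}

We add one more color $\pi$. The strands of color $\pi$ in a bordism form an
abstract oriented 1-manifold. Apply to it the one-dimensional field theory
that sends a positive point to an odd line, apply $V$ to what remains after
these strands are erased, and take the tensor product. This extends $V$ to a
symmetric monoidal functor for the colors $I\cup\{\pi\}$. The embedding and
framing of the strands of color $\pi$ do not matter, and each closed one
contributes a factor $-1$. The spaces $V(X)$ are still purely even or purely
odd.

A {\it word} is a finite sequence of signed colors; we omit positive signs.
For words $x,y$, let $S_{x,y}$ be the boundary of a cube, marked as the
boundary of a coupon with input $x$ on the bottom and output $y$ on the top.
Define
\[
\Hom(x,y)=\text{the even part of }V(S_{x,y}).
\]
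Consider a ribbon graph in the cube with input $x$, output $y$ and coupons of
types $(x_r,y_r)$. Thicken the coupons to small cubes and remove their
interiors. We get a bordism from $\bigsqcup_rS_{x_r,y_r}$ to $S_{x,y}$, and
hence a multilinear map
\[
\prod_r\Hom(x_r,y_r)\longrightarrow\Hom(x,y).
\]
Since all vectors involved are even, the order of the coupons causes no signs.
These maps are invariant under isotopy and compatible with substituting a
graph for a coupon. A single coupon with vertical strands gives the identity
map, since its bordism is a cylinder.

Define composition, identities, tensor product, braiding, twist and duality by
their usual pictures. Each axiom of a strict ribbon category is an isotopy of
such pictures (see \cite[Chapter I]{Tu}), so the words form a $\C$-linear
ribbon category. Let $\cC$ be obtained from it by adjoining direct sums.

The space $V(S^2)$ is even of dimension $Z(S^2\times S^1)=1$. So
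$\End(\one)=\C$, with the empty ball as the identity. Capping off with a ball
shows that for a colored link in $S^3$,
\begin{equation}\label{LINKS}
\langle L,\phi\rangle=z^{-1}V(S^3,L).
\end{equation}
In particular, the word $i$ has dimension $s_i/z$. In the same way, the trace
pairing between $\Hom(x,y)$ and $\Hom(y,x)$ is $z^{-1}$ times the map of $S^3$
with two coupons removed. This bordism is a bent cylinder over a marked
sphere, so the trace pairing is nondegenerate.

\begin{claim}\label{FUSION}
The category $\cC$ is semisimple, and its simple objects are the words $i$ and
$i\pi$ $(i\in I)$.
\end{claim}

For words $x,y$ without the letter $\pi$, let $n(x,y)$ be the superdimension
of $V(S_{x,y})$. This is the value of $S_{x,y}\times S^1$, with the link
traced out by the marked points. For one-letter words $i,j$, the exterior of
this link is the product of an annulus with the meridian. So
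\[
n(i,j)=\eps(c_ic_j)=\delta_{ij}.
\]
In general, cut $S_{x,y}\times S^1$ along the torus over the equator. This
writes $n(x,y)$ as the pairing of a vector of $\cB$ depending only on $x$ with
a vector of $\cB^*$ depending only on $y$. Since $\dim\cB=|I|$, the one-letter
words give dual bases. Hence
\[
n(x,x)=\sum_{i\in I}n(x,i)\,n(i,x).
\]
The space $V(S_{x,x})$ is even. The spaces $V(S_{x,i})$ and $V(S_{i,x})$ are
dual to each other and of pure parity. So
\[
\dim\End(x)=\sum_{i\in I}\bigl(\dim V(S_{i,x})\bigr)^2 .
\]
A marked point of color $\pi$ only tensors a space with an odd line, so this
equation holds for all words $x$. For the same reason, one of $\Hom(i,x)$ and
$\Hom(i\pi,x)$ has dimension $\dim V(S_{i,x})$, and the other is $0$.

Let $y$ range over the $2|I|$ words $i$ and $i\pi$, and put
$k_y=\dim\Hom(y,x)$. We have shown that $\End(y)=\C$, that there are no
nonzero morphisms between different $y$, and that $\dim\End(x)=\sum_yk_y^2$.
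Composition $\Hom(x,y)\times\Hom(y,x)\to\End(y)$ is a nondegenerate pairing,
since its trace is. Dual bases for these pairings make
$\bigoplus_yy^{\oplus k_y}$ a retract of $x$. The corresponding idempotent $e$
satisfies $\dim e\End(x)e=\sum_yk_y^2=\dim\End(x)$, so $e=\id_x$. This proves
the claim.

\begin{claim}
The category $\cC$ is nearly modular.
\end{claim}

By construction, $\pi$ is simple and transparent, with twist $1$ and dimension
$-1$. In particular, it is not isomorphic to $\one$. The exterior of the Hopf
link is a bent cylinder over the torus, so the $I\times I$ matrix of Hopf link
invariants is nonsingular. The row of a transparent $i$ is proportional to
$(\dim j)_{j\in I}$, so at most one $i\in I$ is transparent. Moreover, $i\pi$
is transparent if and only if $i$ is. So there are at most two transparent
simple objects, and they are $\one$ and $\pi$.

\medskip

It remains to check the formula. Put $D=1/z$. We have
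$\sum_is_i^2=\eps(1)=Z(S^2\times S^1)=1$, and so $\dim\cC=2D^2$. Surgery on a
component is the same as coloring it by $1=\sum_is_ic_i$, and $s_i=z\dim i$.
By (\ref{LINKS}),
\[
Z(M_L)=z^{m+1}\sum_{\phi:\,\{K_1,\dots,K_m\}\to I}
\Bigl(\prod_{r=1}^m\dim\phi(K_r)\Bigr)\langle L,\phi\rangle .
\]
Replacing the color $i$ of a component by $i\pi$ changes the sign of both its
dimension and $\langle L,\phi\rangle$. So the sum over all colorings by simple
objects is $2^m$ times the sum above. This proves (\ref{SURGERY}).

\subsection{Proof of Corollary \ref{RIGID}}

By Lemma \ref{SAWIN}, it is enough to consider theories with $\dim Z(S^2)=1$.
Up to equivalence there are only countably many ribbon fusion categories
(Ocneanu rigidity, see \cite{ENO}). So Theorem \ref{MAIN} leaves only
countably many invariants. The field automorphisms of $\C$ act on the set of
these invariants, and a transcendental number has an uncountable orbit. Hence
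all values are algebraic.

The mapping cylinder of the Dehn twist along $\gamma$ is obtained from
$\Sigma\times[0,1]$ by $\pm1$-surgery on $\gamma\times\{1/2\}$. So the twist
acts as $\rho_\gamma(\tau)$, where $\tau\in\cB$ is the vector of a fixed solid
torus. In particular, $m_\tau$ is the Dehn twist along the second factor of
$\T$, which changes the framing of a colored knot by $\pm1$. Evaluating on the
unknot, we see that $\chi_i(\tau)=\theta_i^{\pm1}$, where $\theta_i$ is the
twist of $i$ in $\cC$. The twists of a ribbon fusion category are roots of
unity (Vafa's theorem, see \cite[Section 8.18]{EGNO}). As $\cB$ is semisimple,
$\tau$ has finite order, and so has $\rho_\gamma(\tau)$.

\section{Proof of Theorem \ref{EXAMPLE}}

We work with manifolds equipped with a double cover, and make two
constructions with values in $\sVec$. Each violates the gluing law by a scalar
factor, and the two factors cancel in the tensor product. Summing over the
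double covers then removes all odd vectors.

The first construction is a doubled and twisted form of the abelian theory of
Frohman and Nicas \cite{FN} (see also Donaldson \cite{Do}). The failure of
such theories to respect gluing along disconnected surfaces was studied by
Kerler \cite{Ke}. The combination is suggested by what one expects of
Rozansky--Witten theory \cite{RW} for a complex torus modulo $\pm1$, but the
proof does not use that theory.

Let $E=\C/\Z[i]$. For a manifold $X$ with a principal $\{\pm1\}$-bundle
$\alpha$, let $E_\alpha$ and $\C_\alpha$ be the associated local systems. A
connected $X$ is {\it untwisted} if $\alpha$ is trivial, and {\it twisted}
otherwise. We write $H^0(X)=H^0(X;E_\alpha)$. For connected $X$, this group is
isomorphic to $E$ in the untwisted case. In the twisted case it is the
2-torsion subgroup $E[2]$, of order $4$.

Throughout, $M:\Sigma_0\to\Sigma_2$ is the composite of
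$M':\Sigma_0\to\Sigma_1$ and $M'':\Sigma_1\to\Sigma_2$, all carrying the
restrictions of one double cover. We put
\[
K={\rm coker}\bigl(H^0(M')\oplus H^0(M'')\to H^0(\Sigma_1)\bigr),
\]
where the map is the difference of the restrictions.

\subsection{A lemma about flat bundles}

Let $J(X)=H^1(X;E_\alpha)$. Cellular cochains show that this is a compact
abelian complex Lie group with Lie algebra $H^1(X;\C_\alpha)$, and that
restriction maps are holomorphic homomorphisms. For a surface, let
\[
F(\Sigma)=H^*(J(\Sigma);\C),
\]
graded by the parity of the degree. For a bordism with restriction maps $a$
and $b$ from $J(M)$ to the groups of its incoming and outgoing boundaries, let
\[
F(M)=b_!\,a^*.
\]
Here $b_!$ is the Gysin map for the complex orientations. These maps are even.
They respect disjoint unions by the K\"unneth formula, and cylinders give the
identity.

\begin{lemma}\label{FLAT}
$F(M)=\#K\cdot F(M'')F(M')$.
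\end{lemma}

\begin{proof}
If $q$ is a surjective homomorphism of compact complex Lie groups, then
\begin{equation}\label{PUSH}
q_!\,q^*=\#(\ker q)\cdot\id .
\end{equation}
This follows from the projection formula: $q_!(1)$ is the order of the kernel
if this is finite, and has negative degree otherwise.

Let $b':J(M')\to J(\Sigma_1)$ and $a'':J(M'')\to J(\Sigma_1)$ be the
restrictions. Let $\delta:J(M')\times J(M'')\to J(\Sigma_1)$ be their
difference, and let $P=\ker\delta$. The group $P$ maps to $J(\Sigma_0)$ and
$J(\Sigma_2)$. Pulling back and pushing forward gives a map
$F_P:F(\Sigma_0)\to F(\Sigma_2)$. The Mayer--Vietoris sequence yields an exact
sequence
\[
0\to K\to J(M)\to P\to0 .
\]
So $F(M)=\#K\cdot F_P$ by (\ref{PUSH}), and we have to show that
$F_P=F(M'')F(M')$.

If $\delta$ has open image, then $b'$ and $a''$ are transverse and $P$ is
their fiber product. The equation is then the base change formula for Gysin
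maps.

Suppose that the image of $\delta$ is not open. We show that both sides
vanish. Choose $v$ in the identity component of $J(\Sigma_1)$ but outside the
image of $\delta$. The map $b'$ is homotopic to $b'+v$, whose image is
disjoint from that of $a''$. So $(a'')^*b'_!=0$, and $F(M'')F(M')=0$.

For the other side, let $d_k=\dim J(\Sigma_k)$. The local system $\C_\alpha$
is self-dual. So by Poincar\'e--Lefschetz duality, for every 3-manifold $X$
the image of $J(X)$ in $J(\partial X)$ has half the dimension of
$J(\partial X)$. Applying this to $M'$ and $M''$, we get
\[
\dim P>\dim J(M')+\dim J(M'')-d_1
\ge\frac{d_0+d_1}2+\frac{d_1+d_2}2-d_1=\frac{d_0+d_2}2 .
\]
The image of $P$ in $J(\Sigma_0)\times J(\Sigma_2)$ is also the image of
$J(M)$, so it has dimension $(d_0+d_2)/2$. Thus $P$ maps onto this image with
infinite kernel, and $F_P=0$ by (\ref{PUSH}).
\end{proof}

\subsection{A lemma about connected components}

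The second construction uses two commutative Frobenius algebras in $\sVec$.
Let $R$ be the exterior algebra on two odd generators $\eta_1,\eta_2$, and put
$\xi=\eta_1\eta_2$. Its counit is given by
\[
\eps_t(1)=t,\qquad\eps_t(\eta_1)=\eps_t(\eta_2)=0,\qquad\eps_t(\xi)=1 .
\]
The associated form is nondegenerate for every $t$. Let $\chi:R\to\C$ take the
constant term, and let $\iota$ be the parity automorphism of $R$. Let
$N=\C^{16}$ be purely even, with the coordinatewise product and with counit
$1/4$ on each primitive idempotent.

Each of these algebras defines a two-dimensional field theory. Let $R_{k,l}$
and $N_{k,l}$ be the maps that they assign to a sphere with $k$ incoming and
$l$ outgoing holes. We need three facts.

\begin{itemize}
\item[(a)] Inserting $\xi$ into an additional incoming hole of $R_{k,l}$, or
applying $\chi$ to an additional outgoing hole, gives
$\xi^{\otimes l}\chi^{\otimes k}$. Indeed, $\xi r=\chi(r)\xi$ and
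$\eps_t(\xi r)=\chi(r)$, so the coproduct of $\xi$ is $\xi\otimes\xi$.

\item[(b)] For $R$, joining an outgoing hole to an incoming hole of the same
sphere through $\psi\in\{\id,\iota\}$ is the same as inserting the element
whose pairing with $r\in R$ is $\str(m_r\psi)=\chi(r)\str(\psi)$. Here $\str$
is the supertrace. This element is $0$ for $\psi=\id$, and $4\xi$ for
$\psi=\iota$.

\item[(c)] For $N$, joining an outgoing hole to an incoming hole of the same
sphere gives a factor $4$. Also $N_{0,0}=4$.
\end{itemize}

For a connected twisted surface, put $U(\Sigma)=N$. For a connected untwisted
surface, let $U(\Sigma)$ be a copy of $R$: each of the two sections of
$\alpha$ identifies it with $R$, and the two identifications differ by
$\iota$. Note that $\xi$ and $\chi$ do not depend on the section.

Let $X$ be a connected bordism with $k$ incoming and $l$ outgoing untwisted
boundary components, and $k'$ incoming and $l'$ outgoing twisted ones. Put
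\[
U(X)=\begin{cases}
R_{k,l}&\text{if $X$ is untwisted},\\
N_{k',l'}\otimes\xi^{\otimes l}\chi^{\otimes k}&\text{if $X$ is twisted}.
\end{cases}
\]
In the first case $k'=l'=0$, and we use one section over $X$ to identify all
boundary spaces with $R$. The choice does not matter, because $R_{k,l}$ is
even. Extend $U$ to disjoint unions by tensor products. Cylinders give the
identity.

\begin{lemma}\label{COMP}
$U(M'')U(M')=\#K\cdot U(M)$.
\end{lemma}

\begin{proof}
Start from $M'\sqcup M''$, and glue along the components of $\Sigma_1$ one at
a time. In one step we pass from $X$ to $X'$ by identifying an outgoing and an
incoming copy of a connected surface $\Gamma$. The difference of the two
restrictions is a map $H^0(X)\to H^0(\Gamma)$ with kernel $H^0(X')$. Let
$K_\Gamma$ be its cokernel. The groups $K_\Gamma$ are the successive quotients
of a filtration of $K$, so $\#K=\prod_\Gamma\#K_\Gamma$. It is therefore
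enough to show that contracting $U(X)$ along $\Gamma$ gives
$\#K_\Gamma\cdot U(X')$. Call the components of $X$ containing the two copies
of $\Gamma$ the {\it sides}; they may coincide.

\smallskip
{\it Case 1: $\Gamma$ is twisted.} Then the sides are twisted, and each
restriction map is the identity of $E[2]$. If the sides are different, then
$\#K_\Gamma=1$ and the contraction is $U(X')$. If they coincide, then
$K_\Gamma=E[2]$, and the contraction is $4U(X')$ by (c).

\smallskip
{\it Case 2: $\Gamma$ is untwisted and both sides are twisted.} The
contraction contains the factor $\chi(\xi)=0$. The group $K_\Gamma$ is a
quotient of $E$ by a finite subgroup, so $\#K_\Gamma=0$.

\smallskip
{\it Case 3: the sides are different and at least one is untwisted.} The
restriction from an untwisted side is onto, so $\#K_\Gamma=1$. If both sides
are untwisted, choose sections that agree on $\Gamma$. Two spheres glued along
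one hole form a sphere, so the contraction is $U(X')$. If one side is twisted,
the contraction is $U(X')$ by (a).

\smallskip
{\it Case 4: the sides coincide and are untwisted.} Choose a section over this
component. If it agrees with itself across $\Gamma$, then $K_\Gamma=E$, and
the contraction is $0$ by (b). Otherwise the difference of the restrictions is
multiplication by $\pm2$ on $E$, which is onto, so $\#K_\Gamma=1$. The new
component is then twisted and has no twisted boundary. By (a) and (b), the
contraction assigns to it $4\,\xi^{\otimes l}\chi^{\otimes k}$, where $k$ and
$l$ count its boundary components. This agrees with $U(X')$, because
$N_{0,0}=4$.
\end{proof}

\subsection{From Lemmas \ref{FLAT} and \ref{COMP} to Theorem \ref{EXAMPLE}}

Put $G=F\otimes U$. The two lemmas give
\[
G(M'')G(M')=\#K\cdot\bigl(F(M'')F(M')\bigr)\otimes U(M)=G(M).
\]
No division by $\#K$ is involved. So $G$ is a symmetric monoidal functor from
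bordisms with double covers to $\sVec$.

We now sum over the double covers, as in finite gauge theory \cite{FQ}. Let
$Z_t(\Sigma)$ be the space of families $v=(v_\alpha)$, with
$v_\alpha\in G(\Sigma,\alpha)$, that are compatible with all isomorphisms of
double covers. Thus
\[
Z_t(\Sigma)\cong\bigoplus_{[\alpha]}G(\Sigma,\alpha)^{\Aut(\alpha)} .
\]
For $M:\Sigma_0\to\Sigma_2$ and a double cover $\beta$ of $\Sigma_2$, put
\[
(Z_t(M)v)_\beta=\sum_{[\alpha]}\frac1{|\Aut(\alpha;\Sigma_2)|}\,
G(M,\alpha)\,v_{\alpha|\Sigma_0}.
\]
Here $[\alpha]$ ranges over the isomorphism classes of double covers of $M$
with a given identification with $\beta$ over $\Sigma_2$, and
$\Aut(\alpha;\Sigma_2)$ consists of the automorphisms that are trivial over
$\Sigma_2$. Giving such a cover is the same as giving a cover $\alpha''$ of
$M''$ that extends $\beta$, and then a cover of $M'$ that extends
$\alpha''|\Sigma_1$. By the orbit--stabilizer formula, the weighted sum can be
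computed in these two stages. So $Z_t(M)=Z_t(M'')Z_t(M')$. Cylinders give the
identity, and disjoint unions give tensor products. Thus $Z_t$ is a symmetric
monoidal functor from oriented bordisms to $\sVec$.

\begin{claim}
Every space $Z_t(\Sigma)$ is purely even.
\end{claim}

We may assume that $\Sigma$ is connected. The deck transformation of $\alpha$
acts on $U(\Sigma)$ by the parity automorphism, and on $J(\Sigma)$ by
inversion. The group of components of $J(\Sigma)$ is the torsion subgroup of
$H^2(\Sigma;\Z_\alpha)^2\cong H_0(\Sigma;\Z_\alpha)^2$. This is trivial in the
untwisted case and $(\Z/2)^2$ in the twisted case. So inversion preserves
every component. Each component is a torus, and inversion acts on its $k$-th
cohomology by $(-1)^k$. Hence the deck transformation acts on
$G(\Sigma,\alpha)$ by parity, and its invariants are exactly the even vectors.

\medskip

So $Z_t$ takes values in ordinary vector spaces and is a TQFT. It remains to
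read off its properties.

The sphere and $S^3$ with three balls removed are simply connected, so their
covers are trivial and their groups $J$ are points. The sphere algebra is
therefore the even part of $R$, which is $\C[\xi]/(\xi^2)$.

Let $M$ be closed and connected. Since $E$ is divisible,
$J(M)=\Hom(H_1(M;\Z_\alpha),E)$. So $F(M)=\#J(M)=(\#H_1(M;\Z_\alpha))^2$. The
number $U(M)$ is $t$ for the trivial cover and $4$ for the others, and every
cover has two automorphisms. This gives (\ref{ZT}).

Let $\Sigma$ have genus $g$. For the trivial cover, $J(\Sigma)=E^{2g}$. For
each of the other $2^{2g}-1$ covers, $J(\Sigma)$ consists of four tori of real
dimension $4g-4$. In both cases $\dim G(\Sigma,\alpha)=2^{4g+2}$. The even
part has half of this dimension, except for the twisted covers in genus $1$,
where the whole space is even. The totals are $2$, $32+3\cdot64=224$ and
$2^{6g+1}$.

Finally, the summand of $Z_t(\T)$ belonging to the trivial cover contains
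$H^1(J(\T);\C)\otimes\eta_1$. As a representation of the mapping class group,
this is the sum of two copies of $H_1(\T;\C)$, on which the Dehn twist along
an essential curve has infinite order. This completes the proof of Theorem
\ref{EXAMPLE}.

\end{document}
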